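# An essential singularity for planar loop percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lupu proved that the random walk loop soup on the discrete half-plane percolates at every intensity $\alpha>1/2$, even if only loops of diameter at most some finite $n(\alpha)$ are kept. We show that the least such cutoff satisfies $\log n(\alpha)\asymp(\alpha-\frac12)^{-1/2}$. We also show that the threshold of the soup on $\mathbb Z^2$ with small killing $\kappa$ exceeds $1/2$ by order $(\log\kappa)^{-2}$. The proofs use no scaling limit and hold for arbitrary uniformly elliptic conductances.

## 1. Introduction

Fix $\Lambda\ge1$ and give the edges of $\mathbb Z^2$ conductances $w_e\in[1,\Lambda]$. Put $w_x=\sum_{y\sim x}w_{xy}$ and $p(x,y)=w_{xy}/w_x\ge p_0:=1/(4\Lambda)$. A rooted nearest-neighbour loop $\gamma=(x_0,\dots,x_m=x_0)$ of length $|\gamma|=m\ge2$ has mass
$$\mu(\gamma)=\frac1m\prod_{i<m}p(x_i,x_{i+1}).$$
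The loop soup of intensity $\alpha$ is the Poisson process with intensity $\alpha\mu$. Two loops are in the same cluster if a chain of intersecting loops joins them. The case $\Lambda=1$ is the usual random walk loop soup. Distances are measured in the sup norm.

Let $\mathsf H=\mathbb Z\times\mathbb N^*$. For $\mathsf G\in\{\mathbb Z^2,\mathsf H\}$, let $\alpha_c(\mathsf G,n)$ be the percolation threshold of the loops in $\mathsf G$ of diameter at most $n$. Let $\alpha_c^\kappa$ be the threshold on $\mathbb Z^2$ for the killed measure $(1+\kappa)^{-|\gamma|}\mu(\gamma)$, studied in [8, 14].

### Previous results

For $\Lambda=1$, Lupu [16, 17] proved that the soup in $\mathsf H$ percolates if and only if $\alpha>1/2$, that $\alpha_c(\mathsf H,n)\to1/2$, and that $\alpha_c^\kappa\ge1/2$. His supercritical argument rests on the Sheffield–Werner theorem [22] for Brownian loops and gives no rate.

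Later planar work established convergence to CLE [6, 18], sharp arm estimates at $\alpha=1/2$ [5], and convergence of the soup on graphs with an invariance principle [20]. The papers [12, 13] treat the opposite truncation, which removes small Brownian loops on a cylinder. On many transient metric graphs the threshold is $1/2$ [7], but the discrete threshold can be strictly larger [4, 8].

To my knowledge, no rate of convergence was known for $\alpha_c(\mathsf H,n)$ or $\alpha_c^\kappa$.

### New results

**Theorem 1.** There are $c,C>0$, depending only on $\Lambda$, such that for all $n\ge2$,
$$\frac12+\frac c{(\log n)^2}\le\alpha_c(\mathbb Z^2,n)\le\alpha_c(\mathsf H,n)\le\frac12+\frac C{(\log n)^2}.$$
Consequently, for $\alpha>1/2$ close to $1/2$, the least cutoff $n(\alpha)$ at which the loops in $\mathsf H$ percolate satisfies
$$\exp\Big(\frac{c'}{\sqrt{\alpha-1/2}}\Big)\le n(\alpha)\le\exp\Big(\frac{C'}{\sqrt{\alpha-1/2}}\Big).$$

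**Theorem 2.** For all conductances in $[1,\Lambda]$:

(a) The soup in $\mathsf H$ percolates if and only if $\alpha>1/2$.

(b) For small $\kappa>0$, we have $c(\log\kappa)^{-2}\le\alpha_c^\kappa-\frac12\le C(\log\kappa)^{-2}$.

The singularity in Theorem 1 has the Berezinskii–Kosterlitz–Thouless form. No periodicity, ergodicity or invariance principle is assumed.

### Method

Both bounds come from differential inequalities for connection probabilities, optimized over simply connected subdomains of a box of side $N$. Removing a cluster attached to the boundary leaves another such domain, so the inequalities close. The size of a pivotal loop and the scale at which it occurs each contribute a factor $\log N$. For the upper bound we also show that passing from the metric graph to the lattice costs only $O(1/\log N)$ per scale.

Several ideas are borrowed. We combine Russo's formula with the exploration of one cluster as in [7, 11], and we detect clusters with boundary excursions as in [18]. Lemma 4 is a form of Ancona's strong barrier estimate [1]. The moment bound in Lemma 9 adapts an argument of Schramm and Sheffield [21]. The final block construction is that of [16].

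## 2. Tools

Unless stated otherwise, constants, including those implicit in $\lesssim$ and $\asymp$, depend only on $\Lambda$. We write $B(v,s)$ for the lattice box of radius $s$ about $v$.

### 2.1 Walks in domains

A *domain* is a finite connected set $D\subset\mathbb Z^2$ with connected complement. The set $\partial D$ of edges leaving $D$ is cyclically ordered, and an *arc* is an interval in this order. Write $x_b$ for the inner endpoint of $b\in\partial D$, and $\rho(v)=\operatorname{dist}(v,D^c)$.

For $E,E'\subset\partial D$ and $K\subset D$, define:

- $\psi_E(v)$, the probability that the walk from $v$ exits $D$ through $E$;
- $\nu_E=\sum_{b\in E}w_bP_{x_b}$, a measure on walks killed on leaving $D$;
- $Z(E,E')=\nu_E(\text{exit through }E')$ and $Z(E,K)=\nu_E(\text{hit }K)$.

By reversibility, $Z(E,E')=Z(E',E)$ and
$$\nu_E[\text{number of visits to }v]=w_v\psi_E(v).\tag{1}$$

We use the following standard estimates [3, 10], [9, §2].

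**(W1)** The walk satisfies the Harnack inequality and, subject to parity, two-sided Gaussian bounds. These include the lower bound of order $s^{-2}$, at times of order $s^2$, in the bulk of a box of radius $s$ with killing outside. In particular, the walk follows a tube, or makes a circuit in an annulus, with probability bounded below in terms of the shape.

**(W2)** (Beurling.) There is $\beta\in(0,1)$ with the following property. If a connected set meets $B(v,s)$ and $B(v,s')^c$, where $1\le s<s'$, then the walk from $v$ leaves $B(v,s')$ before hitting that set with probability $\lesssim(s/s')^\beta$.

**(W3)** The Green function of a domain satisfies $G_D(u,v)\lesssim1+\log_+\frac{\rho(v)}{1+|u-v|}$.

We also use two theorems of Chelkak [9, Propositions 3.1 and 3.3, Theorem 3.5]. They hold uniformly over all domains, for edge weights bounded above and below.

**(F1)** If both closed arcs between $a,b\in\partial D$ have harmonic measure at least $\sigma>0$ from $v$, then $Z(a,b)\le C(\sigma)\psi_a(v)\psi_b(v)$.

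**(F2)** If $a,b,b'\in\partial D$ are distinct and $[b,b']$ is the closed arc not containing $a$, then
$$Z(b,b')\asymp\frac{Z(a,b)Z(a,b')}{Z(a,[b,b'])^2}.$$

Call $K\subset D$ *attached* if each of its components contains some $x_b$. Call it *thick at $v$* if it contains a connected set through $v$ of diameter at least $\lfloor\rho(v)/10\rfloor$, and *thick* if this holds at every $v\in K$. Attached sets are thick, and so are the boxes $B_v=B(v,\rho(v)/10)$.

**Lemma 1.** We have $Z(E,B(v,\rho(v)/4))\lesssim\psi_E(v)$. If $K$ is thick at $v$, then
$$\nu_E(\text{hit }K,\text{ exit through }E')\gtrsim\psi_E(v)\psi_{E'}(v).$$
In particular, $Z(E,K)\gtrsim\psi_E(v)$.

*Proof.* Write $\rho=\rho(v)$. By (1) and Harnack, the $\nu_E$-expected times spent in $B_v$ and in $B(v,\rho/2)$ are both $\asymp\rho^2\psi_E(v)$. A walk that hits $B(v,\rho/4)$ then spends expected time $\gtrsim\rho^2$ in $B(v,\rho/2)$. This gives the first claim.

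By (W3), a walk from any point spends expected time $\lesssim\rho^2$ in $B_v$. Hence $Z(E,B_v)\gtrsim\psi_E(v)$. From $B_v$, the walk hits $K$ before leaving $B(v,\rho/2)$ with probability at least $c$, by (W1). Now apply Harnack to $\psi_{E'}$. ∎

Fix $\sigma=p_0/10$. Let $J$ be an arc, and list $\partial D\setminus J$ in order as $b_1,\dots,b_m$. If $\psi_J(v)\le\sigma$, define the arc
$$I_v=\{b_i:\ \psi_{\{b_1,\dots,b_i\}}(v)\ge\sigma,\ \ \psi_{\{b_i,\dots,b_m\}}(v)\ge\sigma\}.$$
By construction and (F1),
$$\psi_{I_v}(v)\ge1-3\sigma,\qquad Z(J,b)\lesssim\psi_J(v)\psi_b(v)\quad(b\in I_v).\tag{2}$$

**Lemma 2.** There is $c_0>0$ such that if $K$ is thick and $Z(J,K)\le c_0$, then $\psi_J\le\sigma$ on $K$, and the *shadow* $O=\bigcup_{v\in K}I_v$ satisfies $Z(J,O)\lesssim Z(J,K)$. If $K$ is also connected, then $O$ is an arc.

*Proof.* The first claim follows from Lemma 1. For $b\in O$, (2) and Lemma 1 give $Z(J,b)\lesssim\nu_J(\text{hit }K,\text{ exit through }b)$. Sum over $b$. If $v,v'\in K$ are neighbours, then $\psi_{I_v}(v')\ge p_0(1-3\sigma)>3\sigma$, so $I_v$ meets $I_{v'}$. ∎

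**Lemma 3.** Let $s,M\ge1$ and $\rho(v)\le Ms$. The loops in $D$ that meet $B(v,s)$ and have diameter at least $s/M$ have mass at most $C(M)$.

In particular, the loops meeting $B(v,s)$ with diameter in $[s,2s]$ have mass $\lesssim1$, and the loops in a box of side $N$ have mass $\lesssim N^2$.

*Proof.* Cover $B(v,s)$ by $C(M)$ boxes $B(u,s')$, where $s'=s/(10M)$. It suffices to consider loops that meet $B(u,s')$ and leave $B(u,4s')$. Decomposing them at successive returns shows that their mass is $\sum_{j\ge1}\operatorname{tr}(T^j)/j$. Here $T$ is the kernel for leaving $B(u,4s')$ and then re-entering $B(u,s')$, with killing outside $D$.

The row sums of $T$ are at most $1-c(M)$. By Harnack, all rows are bounded by a constant times one fixed subprobability measure. Thus $\operatorname{tr}(T^j)\lesssim(1-c(M))^{j-1}$.

For the remaining claims, take $D=B(v,3s)$, and then sum over boxes and dyadic $s$. ∎

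**Lemma 4.** Let $D$ lie in a box of side $N\ge10$. Let $I,J$ be arcs and $z=Z(I,J)$. Then
$$\sum_{v\in D}\frac{\psi_I(v)\psi_J(v)}{\rho(v)^2}\lesssim z\big(\log N+\log_+(1/z)\big).$$

*Proof.* Let $T=\sum_j\rho(X_j)^{-2}$ along the killed walk. By (1), the left side is comparable to $\nu_I[T;\text{ exit through }J]$. The total mass of $\nu_I$ is $\lesssim N^2$. By Jensen's inequality, it therefore suffices to show that $E_xe^{cT}\lesssim N$.

Fix a large $M$, and set $\rho=1/M$ after killing. A *stage* started at $x$ ends when $\rho$ leaves $(\rho(x)/M,M\rho(x))$. Let $Y$ be the ratio of the final to the initial value of $\rho$. Then $Y\le2M$ always, and by (W2), $Y\le1/M$ except with probability $\lesssim M^{-\beta}$. Choose $M$ so that $E Y^{\beta/2}\le1/2$.

During the stage, the walk has probability at least $c$ of being killed in the next $CM^2\rho(x)^2$ steps. So the contribution $T_1$ of the stage to $T$ has a uniform exponential tail, and $Ee^{2cT_1}\le2$ for small $c$. By Cauchy–Schwarz, $E[e^{cT_1}Y^{\beta/4}]\le1$. Iterating over stages gives $E_xe^{cT}\le(M\rho(x))^{\beta/4}\lesssim N$. ∎

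### 2.2 Loops, excursions and the free field

Let $\Omega\subset\mathbb Z^2$ be finite, with values $f_b\ge0$ at the outer ends of the edges $b$ leaving it. Let $\varphi$ be the Gaussian free field with these boundary values. Its density is proportional to $\exp(-\frac12\sum_{xy}w_{xy}(\varphi_x-\varphi_y)^2)$. Given $\varphi$, open each edge $xy$ independently with probability $1-\exp(-2w_{xy}(\varphi_x\varphi_y)_+)$.

We use the following facts from [17], [2, §2] and [18, 19].

**(G1)** Given $|\varphi|$ and the open edges, the sign of $\varphi$ is positive on the open clusters meeting the positive boundary. The other clusters have independent uniform signs.

**(G2)** The open edges can be realized as the edges along which an occupation field is everywhere positive. It is the total occupation field of two independent Poisson processes on the metric graph of $\Omega$, one of loops and one of boundary excursions. The nontrivial lattice traces of the loops form the soup in $\Omega$ at $\alpha=1/2$. The lattice traces of the excursions have intensity $\frac12\sum_{a,b}f_af_b\,\nu_a(\,\cdot\,;\text{ exit through }b)$.

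**(G3)** Suppose $f=\theta$ on $I$, $f=\theta'$ on a disjoint set $J$, and $f=0$ elsewhere. Then an open path joins $I$ to $J$ with probability $1-e^{-2\theta\theta'Z(I,J)}$.

For the soup in a domain $D$ and $K\subset D$, let $\mathcal C(K)$ be the union of $K$ and the loop clusters meeting it. Write $K\leftrightarrow K'$ if $\mathcal C(K)$ meets $K'$. Given $\mathcal C(K)$, the loops avoiding it form an unconditioned soup. For an increasing event $\mathcal A$ of the soup $\mathcal L$ in $D$, Russo's formula reads
$$\frac d{d\alpha}\mathbb P_\alpha(\mathcal A)=\sum_{\gamma\subset D}\mu(\gamma)\,\mathbb P_\alpha(\mathcal L\notin\mathcal A,\ \mathcal L+\gamma\in\mathcal A).$$

For an arc $J$, let $\mathcal E_J^\theta$ be the set of vertices visited by an independent Poisson process of intensity $\frac{\theta^2}2\nu_J(\,\cdot\,;\text{ exit through }J)$.

The inner endpoints of two consecutive boundary edges are joined in $D$ by a path of length at most 2 along their common face. Let $J^\circ$ consist of the inner endpoints of $J$ and these paths. It is connected, and on it $\rho=1$ and $\psi_J\ge p_0^2$. For disjoint arcs $I,J$, put
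$$\mathcal E_J=\mathcal E^1_J\cup J^\circ,\qquad\tau_\alpha(I,J)=\mathbb P_\alpha(\mathcal E_I\leftrightarrow\mathcal E_J).$$

By Lemma 1, any given vertex of $J^\circ$ lies in an independent copy of $\mathcal E_J^1$ with probability at least $c$. Adding such copies and using (G2) and (G3), we get a constant $A_0\ge1$ with
$$\tau_{1/2}(I,J)\le A_0Z(I,J),\qquad\mathbb P_{1/2}(\mathcal E_I^\theta\leftrightarrow\mathcal E_J)\le A_0\theta Z(I,J).\tag{3}$$

Moreover, for every $\alpha$,
$$\psi_I\ge\tfrac12\text{ on }K\quad\Longrightarrow\quad\mathbb P_\alpha(K\leftrightarrow\mathcal E_J)\lesssim\tau_\alpha(I,J).\tag{4}$$
Indeed, $\mathcal C(\mathcal E_J)$ is attached. If it meets $K$, then by Lemma 1, $\mathcal E_I$ hits it with conditional probability at least $c$.

## 3. The lower bound

Fix a box of side $N\ge10$ and put $L=\log N$. For $A\ge1$ and $\zeta\in[1-1/L,1]$, consider the property
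$$\tau_\alpha(I,J)\le A\,Z(I,J)^\zeta\quad\text{for all domains in the box and all disjoint arcs }I,J.\tag{5}$$
For a measure of total mass $\lesssim N^2$ and $f\ge0$, Hölder's inequality gives
$$\int f^\zeta\lesssim\Big(\int f\Big)^\zeta.\tag{6}$$

**Lemma 5.** Under (5), every thick $K$ satisfies $\mathbb P_\alpha(K\leftrightarrow\mathcal E_J)\lesssim A\,Z(J,K)^\zeta$.

*Proof.* We may assume $Z(J,K)\le c_0$. Split the shadow of $K$ into maximal arcs $O_j$, and apply (4) to each set $\{v\in K:I_v\subset O_j\}$. The probability is then $\lesssim A\sum_jZ(O_j,J)^\zeta$. Conclude by (6) and Lemma 2. ∎

**Lemma 6.** Suppose (5) holds at some $\alpha\in[\frac12,1]$. Let $\Xi$ be either $\mathcal E_I$ or $\mathcal E_I^\theta$ with $\theta\le1$, and let $z=Z(I,J)$. Then
$$\frac d{d\alpha}\mathbb P_\alpha(\Xi\leftrightarrow\mathcal E_J)\lesssim A^2L\,z^\zeta\big(L+\log_+(1/z)\big).$$

*Proof.* By Vitali's lemma, choose $\mathcal W\subset D$ so that the boxes $B_v$, $v\in\mathcal W$, cover $D$ and the boxes $B(v,\rho(v)/100)$ are disjoint.

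In Russo's formula, condition on $\mathcal C=\mathcal C(\Xi)$ and on $\mathcal C\cap\mathcal E_J=\emptyset$. Let $D'$ be the component of $D\setminus\mathcal C$ containing $J^\circ$. Since $\mathcal C$ is attached, $D'$ is a domain, and $J$ is an arc of $\partial D'$. The loops and $J$-excursions in $D'$ have their unconditioned laws.

A pivotal loop $\gamma$ meets $\mathcal C$ and satisfies $\gamma\cap D'\leftrightarrow\mathcal E_J$ in $D'$. The set $\gamma\cap D'$ is attached in $D'$. We bound the contribution of the loops meeting $\mathcal C\cap B_v$, for a fixed $v\in\mathcal W$.

*Large loops.* Let $\Gamma$ be the set of loops in $D$ that meet $B_v$ and have diameter at least $\rho(v)/100$. By Lemma 3, $\mu(\Gamma)\lesssim1$.

In an unconditioned system in $D$, let $q=\mathbb P(B_v\leftrightarrow\mathcal E_J)$. Let $q_\gamma$ be the probability that $\gamma\leftrightarrow\mathcal E_J$ without using loops of $\Gamma$. Then $\mathbb P(\gamma\leftrightarrow\mathcal E_J)\le q_\gamma+q$. Considering soups with exactly one loop in $\Gamma$ gives
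$$q\ge\alpha e^{-\alpha\mu(\Gamma)}\sum_{\gamma\in\Gamma}\mu(\gamma)q_\gamma.$$
Connection probabilities in $D'$ are at most those in $D$. So the large loops contribute $\lesssim q\lesssim A\psi_J(v)^\zeta$, by Lemmas 5 and 1.

*Small loops.* Consider diameters in $[s,2s)$, for a dyadic $s$ with $1\le s\le\rho(v)/100$. Cover $\mathcal C\cap B_v$ by boxes $B(u,s)$ with $s$-separated centres $u\in\mathcal C\cap B_v$. The loops of this size meeting $B(u,s)$ lie in $B(u,3s)$ and have mass $\lesssim1$.

We have $B(u,6s)\subset B(v,\rho(v)/4)$, and $\mathcal C$ joins $u$ to the complement of $B(u,6s)$. So a walk in $D'$ that reaches $B(u,3s)$ has probability at least $c$ of first hitting $\mathcal C$ inside $B(u,6s)$. These boxes have bounded overlap. Hence
$$\sum_uZ_{D'}(J,B(u,3s)\cap D')\lesssim Z_D(J,B(v,\rho(v)/4))\lesssim\psi_J(v).$$
By Lemma 5 in $D'$ and (6), this scale contributes $\lesssim A\psi_J(v)^\zeta$. There are $\lesssim L$ scales.

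Finally, $\mathbb P(\mathcal C\cap B_v\ne\emptyset)\lesssim A\psi_I(v)^\zeta$ by Lemmas 5 and 1. So the derivative is
$$\lesssim A^2L\sum_{v\in\mathcal W}(\psi_I(v)\psi_J(v))^\zeta.$$
Apply (6), Harnack and Lemma 4. ∎

**Bootstrap.** For a large constant $M_0$ and $0\le\varepsilon\le1/(M_0L^2)$, set
$$A(\varepsilon)=2A_0e^{M_0L^2\varepsilon},\qquad\zeta(\varepsilon)=1-M_0L\varepsilon.$$
We claim that (5) holds strictly at $\alpha=\frac12+\varepsilon$ with these parameters.

This is true at $\varepsilon=0$ by (3). There are finitely many triples $(D,I,J)$. If the claim fails, consider the first $\varepsilon$ at which equality holds for one of them. At that point (5) holds, and $z=Z(I,J)<1$ because $A\ge2$. Moreover,
$$\frac d{d\alpha}\tau_\alpha(I,J)\ge\frac d{d\varepsilon}(Az^\zeta)=M_0L\,Az^\zeta\big(L+\log(1/z)\big).$$
Since $A\le2eA_0$, this contradicts Lemma 6 when $M_0$ is large. The claim follows.

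Integrating Lemma 6 and using (3), we obtain, for $\theta\le1$, $Z(I,J)\lesssim1$ and $\varepsilon\le1/(M_0L^2)$,
$$\mathbb P_{1/2+\varepsilon}(\mathcal E_I^\theta\leftrightarrow\mathcal E_J)\lesssim\theta+\varepsilon L^2.\tag{7}$$

**Proposition 7.** For each $\eta>0$ there are $M\in\mathbb N$ and $c>0$ with the following property. Let $n\ge2$, $N=Mn$ and $\alpha\le\frac12+c/(\log n)^2$. Then the edges of loops of diameter at most $n$ cross a given $3N\times N$ rectangle in the short direction with probability at most $\eta$.

*Proof.* Choose coordinates so that the rectangle is $[N,4N]\times[2n,N+2n]$. For large $M$, all relevant loops lie in $D=[1,5N]\times[1,2N]$. Let $I$ and $J$ be the bottom and top sides of $D$. Then $Z(I,J)$ is at most the effective conductance between these sides, which is $\lesssim1$.

Suppose a crossing $\pi$ exists. By Lemma 1, $\mathcal E_J$ hits $\pi$ with probability at least $c$.

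For each dyadic $s\in[4n,N/2]$, take $v\in\pi$ at height $s$. The two intervals of $I$ at horizontal distance in $(s/2,s]$ from $v$ each have harmonic measure at least $c$ from $v$. By Lemma 1, the excursions from $I$ to $I$ that hit $\pi$ and whose endpoints are at distance in $(s,2s]$ have mass at least $c$. These families are disjoint for different $s$. So $\mathcal E_I^\theta$ hits $\pi$ with probability at least $1/2$, once $M$ is large in terms of $\theta$.

By (7), the crossing probability at $\frac12+\varepsilon$ is therefore $\lesssim\theta+\varepsilon(\log 5Mn)^2$. Choose first $\theta$, then $M$, then $c$. ∎

## 4. The upper bound

### 4.1 Setups and seeds

Let $N$ be large and $L=\log N$. Put
$$R=[1,12N]\times[1,2N],\qquad Q=[1,N]\times[1,2N].$$
Let $a\in\partial R$ be the edge with $x_a=(1,N)$. Let $\psi_*$ be the value of $\psi_a$ at $(6N,N)$ in the domain $R$. By Lemma 1 and (W2), $\psi_*\lesssim N^{-\beta}$.

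Let $R_0=\{v\in R:|v-x_a|\ge N/4\}$ and $E_0=\{b\in\partial R:|x_b-x_a|\ge N/8\}$. By (F1) at $(6N,N)$, we have $Z(a,E_0)\lesssim\psi_*$. Also $\psi_{E_0}\ge c$ on $R_0$. Together with Lemma 1, this gives, in $R$,
$$\max_{R_0}\psi_a\lesssim Z(a,R_0)\lesssim\psi_*.\tag{8}$$

A *setup* is a pair $(D,\lambda)$, where $D$ is a domain with $Q\subset D\subset R$ and $0<\lambda\le1/\psi_*$. In a setup, for $K\subset D$ and $E\subset\partial D$, write
$$H=\lambda\psi_a,\qquad g(K)=\max_KH,\qquad h(K)=\lambda Z(a,K),\qquad\omega(E)=\lambda Z(a,E).$$
If one pictures $D$ as a half-plane with $a$ at infinity, then $H$ is height, $h$ is size and $\omega$ is boundary length.

By (8), Lemma 1 and (W2),
$$g(K)\lesssim h(K)\lesssim1\quad\text{for attached }K\subset D\setminus Q,\tag{9}$$
$$H(v)\lesssim(\rho(v)/N)^\beta\quad\text{if }|v-x_a|\ge N/2,\tag{10}$$
$$\lambda\gtrsim N^{\beta/2}\quad\text{if }H\ge N^{-\beta/2}\text{ somewhere outside }Q.\tag{11}$$

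Let $k=\lceil4/\beta\rceil+3$ and $\ell=\lfloor\delta L\rfloor$, where the small constant $\delta$ is fixed in Proposition 10. Define two sets of scales:
$$\mathcal T=\{2^{-j}:1\le j\le\ell\},\qquad\mathcal R=\{2^{-j}:k\ell<j\le(k+1)\ell\}.$$
We take $\delta$ small enough that $r\ge N^{-\beta/2}$ for all $r\in\mathcal R$. Implicit constants do not depend on $\delta$ until it is fixed, and $N$ is large in terms of all constants.

An *$r$-seed* is a connected attached set $K$ with $g(K)\ge r$ and $h(K)\le C_*r$. The constant $C_*$ is chosen in Lemma 8. A set $K$ *reaches $t$* if $\mathcal C(K)$ meets $Q$ or $g(\mathcal C(K))\ge t$. Define
$$F_\alpha(r,t)=\min\mathbb P_\alpha(K\text{ reaches }t),\qquad S_\alpha(t)=\sum_{r\in\mathcal R}\frac tr\,F_\alpha(r,t).$$
The minimum is over all setups and all their $r$-seeds, with $\min\emptyset=1$. Only finitely many events occur in it. So $F$ and $S$ are nondecreasing and locally Lipschitz in $\alpha$.

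### 4.2 Counting pivotal loops

**Lemma 8.** Let $(D,\lambda)$ be a setup. Let $\mathcal C\subset D\setminus Q$ be connected and attached, with $g(\mathcal C)\ge2^{-2\ell}$. Let $D'$ be the component of $D\setminus\mathcal C$ containing $Q$. Then, for $t\in\mathcal T$,
$$\sum_{\gamma\subset D,\ \gamma\cap\mathcal C\ne\emptyset}\mu(\gamma)\,\mathbb P_\alpha\big(\gamma\cap D'\text{ reaches }t\text{ in }(D',\lambda)\big)\gtrsim\frac{g(\mathcal C)}t\,S_\alpha(t).$$

*Proof.* Primes refer to the setup $(D',\lambda)$. Let $C_H$ be the Harnack constant for the boxes $B(z,\rho'(z)/2)$. For $r\in\mathcal R$ and a large constant $M$ chosen in Step 2, set
$$W_r=\{u\in D':\ r\le H'(u)\le C_H^2r/p_0,\ \ \rho(u)\ge10M\rho'(u)\}.$$

*Step 1: there are many roots.* We show that
$$\sum_{u\in W_r}\rho'(u)^{-2}\gtrsim g(\mathcal C)/r.\tag{12}$$

Put $y=2^{-2\ell-1}$. By the choice of $k$, $r=o(y^{1+2/\beta})$. By the maximum and minimum principles, $D_y=\{H\ge y\}$ is a domain containing $x_a$, and the function $\lambda\psi_a$ of this domain is at least $H-y$. The set $\mathcal C\cap D_y$ is attached in $D_y$. Lemma 1 therefore gives
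$$\lambda\nu_a(\text{hit }\mathcal C\text{ before leaving }D_y)\gtrsim g(\mathcal C).$$

Along such a walk, $H'$ starts at a value at least $\lambda p_0\gg1$, by (11). Just before the walk hits $\mathcal C$, we have $H'\lesssim N^{-\beta}\ll r$, by (10). Neighbouring values of $H'$ have ratio at least $p_0$. So, before hitting $\mathcal C$, the walk visits
$$Y=\{z\in D_y\cap D':\ C_Hr\le H'(z)\le C_Hr/p_0\}.$$

Every $z\in Y$ has $\rho(z)\gtrsim Ny^{1/\beta}$. If $|z-x_a|\ge N/2$, this follows from (10). Otherwise $z$ is at distance at least $N/2$ from $\mathcal C$, and (9) and (W2) give
$$y/2\le H(z)-H'(z)\le g(\mathcal C)\,P_z(\text{hit }\mathcal C\text{ before leaving }D)\lesssim(\rho(z)/N)^\beta.$$

Let $s=cNy^{1/\beta}/M$ with $c$ small. If $z\in Y$ and $\rho'(z)\le s$, then $B(z,\rho'(z)/2)\subset W_r$. The points of $Y$ with $\rho'>s$ are covered by $\lesssim(N/s)^2$ boxes of radius $s/4$ centred at such points. By Lemma 1, their total $h'$ is $\lesssim r(N/s)^2=o(y)$.

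Thus $h'(\{z\in Y:\rho'(z)\le s\})\gtrsim g(\mathcal C)$. After a visit to this set, the expected sum of $\rho'^{-2}\mathbf 1_{W_r}$ along the walk is at least $c$. By (1),
$$\sum_{u\in W_r}H'(u)\rho'(u)^{-2}\gtrsim g(\mathcal C),$$
which gives (12).

*Step 2: loops at these roots contain seeds.* Fix $u\in W_r$ and write $\rho'=\rho'(u)$. By (11), $\psi'_a(u)\le\sigma$. So the arc $I_u\subset\partial D'$ is defined for $J=\{a\}$. Let $V=\{\psi'_{I_u}\ge1/2\}$. By (2),
$$h'(V)\le2\omega'(I_u)\lesssim H'(u)\lesssim r.$$
Choose $C_*$ so that this reads $h'(V)\le C_*r$.

By (2), the walk from $u$ visits $D'\setminus V$ before exiting $D'$ with probability at most $6\sigma<1/4$. Choose $M$ so that, with probability at least $1/2$, it exits $D'$ within time $M\rho'^2$ and without leaving $B(u,M\rho')$. With probability at least $1/4$, it does so while staying in $V$. Its trace before the exit is then an $r$-seed of $(D',\lambda)$. It exits into $\mathcal C$, because $B(u,3M\rho')\subset D$.

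By (W1), for each even $m\in[2M\rho'^2,4M\rho'^2]$, the walk is then back at $u$ at time $m$, without having left $B(u,3M\rho')$, with conditional probability $\gtrsim\rho'^{-2}$. Sum over $m$ with weights $1/m$. We find that the loops in $D$ rooted at $u$ that meet $\mathcal C$ and contain an $r$-seed of $(D',\lambda)$ have mass $\gtrsim\rho'(u)^{-2}$.

Loops with different roots are distinct, and each $u$ lies in boundedly many sets $W_r$. By (12), the sum in the lemma is $\gtrsim\sum_{r\in\mathcal R}F_\alpha(r,t)\,g(\mathcal C)/r$. ∎

### 4.3 Metric graph clusters rarely touch the boundary

Let $D$ be a domain, $a\in\partial D$, and $U\subset D$ a connected set containing $x_a$. Consider the field of §2.2 on $D\setminus U$, with value $0$ outside $D$. Assume its prescribed values on $U$ are at least $1$, and at most $1/p_0$ at vertices adjacent to $D\setminus U$. Declare the edges within $U$ open and those of $\partial D$ closed. Order $\partial D$ clockwise, starting from $a$.

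**Lemma 9.** Let $E\subset E'$ be arcs not containing $a$. Write $E'_{<b}$ and $E'_{>b}$ for the parts of $E'$ before and after $b$. Then
$$\mathbb P(\text{an open path joins }U\text{ to some }x_b,\ b\in E)\cdot\min_{b\in E}Z(E'_{>b},E'_{<b})\lesssim\sum_{b\in E'}\mathbb E\varphi_{x_b}.$$

*Proof.* Follow the outer boundary of the $\frac14$-neighbourhood of the open cluster of $U$. Start where this curve crosses $a$, and keep the cluster on the right. The curve reveals edges one at a time: it runs along open edges and crosses closed ones. It crosses every edge of $\partial D$ incident to the cluster.

Stop when the curve first crosses an edge of $E$, or when it closes up. Call the cluster vertices it has passed *visited*. Let $\mathcal F$ record the revealed edges and their states, and put $f(v)=\mathbb E[\varphi_v\mid\mathcal F]$. By (G1), $f\ge0$. Let $V$ be the set of vertices of $D\setminus U$ incident to a revealed edge. Then $f$ is harmonic on $D\setminus(U\cup V)$.

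Suppose the curve stops at $b\in E$.

*Step 1: $f\ge c$ at visited vertices.* Given $\mathcal F$ and all other values of the field, the density of $\varphi_v$ at $s$ is proportional to
$$e^{-w_vs^2/2}\prod_{y\sim v}k_y(w_{vy}s\varphi_y).$$
Here $k_y(x)$ equals $e^x$ if $vy$ is unrevealed, $e^{-|x|}$ if it is revealed closed, and $2\sinh(x)\mathbf 1_{x>0}$ if it is revealed open.

Fix the sign of $s$ and put $u=|s|$. Since $\coth x\le1+1/x$, the logarithmic derivative of the density in $u$ lies between
$$-w_vu-\sum_yw_{vy}|\varphi_y|\qquad\text{and}\qquad-w_vu+{\sum_y}^*w_{vy}|\varphi_y|+\frac4u,\tag{13}$$
where $\sum^*$ omits the revealed closed edges. Write $e(v)=\mathbb E[|\varphi_v|\mid\mathcal F]$. The upper bound in (13) gives
$$e(v)\le3+{\sum_y}^*p(v,y)e(y).\tag{14}$$

Let $M=\max(1/p_0,\max_Ve)$, which is finite. Given $\mathcal F$ and $\varphi|_V$, the field on $D\setminus(U\cup V)$ is a free field, with variance at most 1 at neighbours of $V$. So $e\le M+1$ at all neighbours of $V$. By (14), $e(v)\le C+(1-p_0)M$ whenever $v\in V$ is incident to a revealed closed edge or adjacent to $U$.

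Between two consecutive crossings, the curve runs along at most three sides of one face. So every other $v\in V$ has a neighbour in $V$ incident to a revealed closed edge. Using (14) again gives $M\le C+(1-p_0^2)M$, and hence $M\lesssim1$.

Thus, for $v\in V$, all neighbouring values are bounded by a constant with conditional probability at least $1/2$. The lower bound in (13) then gives $\mathbb P(|\varphi_v|\ge1\mid\mathcal F)\ge c$. At visited vertices $\varphi_v>0$, so $f(v)\ge c$. On $U$ we have $f\ge1$.

*Step 2: planarity.* The unit squares centred at the vertices of $D$ form a closed Jordan domain. The explored curve, extended along $a$ and $b$, is a crosscut of it. The midpoints of the edges of $E'_{<b}$ lie on its left, and those of $E'_{>b}$ lie on its right.

Both endpoints of a revealed open edge are visited. A revealed closed edge with an unvisited endpoint is crossed exactly once, so that endpoint lies on the left. Hence an unvisited vertex on the right is incident to no revealed edge.

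It follows that a walk from $x_{b'}$, with $b'\in E'_{>b}$, stays on the right and avoids $V$ until it hits a visited vertex. In particular, it must hit one in order to exit through $E'_{<b}$. Stop the walk when it hits a visited vertex or $U$, or exits $D$. Step 1 gives $f(x_{b'})\ge c\,\psi_{E'_{<b}}(x_{b'})$.

Therefore $\sum_{b'\in E'}f(x_{b'})\gtrsim Z(E'_{>b},E'_{<b})$ when the curve stops at $b$. Take expectations and use $f\ge0$. ∎

### 4.4 The estimate at intensity 1/2

**Proposition 10.** If $\delta$ is small enough, then $F_{1/2}(r,t)\gtrsim r/t$ for all $r\in\mathcal R$ and $t\in\mathcal T$.

*Proof.* Let $K$ be an $r$-seed in a setup $(D,\lambda)$. We may assume $K\cap Q=\emptyset$ and $g(K)<t$. Put $\mathcal C=\mathcal C(K)$ and $h=h(\mathcal C)$.

*Step 1: a tail bound.* We show that
$$\mathbb P_{1/2}(h\ge x)\lesssim r/x\qquad(x>0).\tag{15}$$
By (8) and Lemma 2, the shadow $O$ of $K$ relative to $\{a\}$ is an arc with $\omega(O)\lesssim r$. Also $\psi_O\ge1/2$ on $K$. Since $h\le\Lambda\lambda$, we may assume $4\omega(O)\le x\le\Lambda\lambda$.

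Extend $O$ on each side by the longest run of edges that avoids $a$ and has $\omega$-measure at most $x/8$. This gives an arc $I$ with $\omega(I)\le x/2$. Let $J=\partial D\setminus I$. By (F2),
$$Z(O,J)\lesssim\frac{\omega(O)}\lambda+\sum_{b\in O}\omega(b)\sum_{b'\in J\setminus\{a\}}\frac{\omega(b')}{\omega([b,b'])^2}\lesssim\frac rx.$$
For the last inequality, note that $\omega([b,b'])>x/8$ and compare the inner sum with an integral.

If $h\ge x$, then some $v\in\mathcal C$ has $\psi_J(v)\ge1/2$, since otherwise $\omega(I)>h/2$. By Lemma 1, $\mathcal E_J$ then hits $\mathcal C$ with probability at least $c$. So, by (4) and (3),
$$\mathbb P(h\ge x)\lesssim\mathbb P(K\leftrightarrow\mathcal E_J)\lesssim Z(O,J),$$
which proves (15).

*Step 2: connection on the metric graph.* Let $\eta<p_0$ be a small constant. The implicit constants below do not depend on it. Put $T=t/\eta$ and $U=\{H\ge T\}$. By (11) and the maximum principle, $U$ is connected and contains $x_a$.

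Consider the free field on $D\setminus U$ with values $H/T$ on $U$ and $0$ outside $D$. Its mean is $H/T$. Couple its open edges with the loops in $D\setminus U$ as in (G2). Let $\mathcal A$ be the event that an open path joins $K$ to $U$.

Choose $z\in K$ with $H(z)\ge r$. Pick one vertex of $K$ at each distance $0,\dots,\lfloor\rho(z)/10\rfloor$ from $z$, and let $Y$ be the average of $\varphi$ over these vertices. Then $Y$ is Gaussian. Its mean is $\gtrsim r/T$ by Harnack, and its variance is $\lesssim1$ by (W3). By (G1), $Y$ is conditionally symmetric on $\mathcal A^c$. Hence
$$\mathbb P(\mathcal A)\ge\mathbb E[\operatorname{sign}Y]\gtrsim r/T.\tag{16}$$

*Step 3: comparison with the discrete cluster.* Let $\mathcal N$ be the event that $K$ does not reach $t$. Condition on a value of $\mathcal C$ for which $\mathcal N$ holds. Let $D'$ be the component of $D\setminus\mathcal C$ containing $Q$. It contains $U$, and no vertex of $U$ is adjacent to $\mathcal C$.

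The edges of $\partial D'$ leading into $\mathcal C$ form an arc $E$. Otherwise a cycle in $D'\cup\mathcal C$ would separate two vertices of the connected set $D^c$. We have $\omega'(E)=h$.

Let $m$ be harmonic on $D'\setminus U$, equal to $H/T$ on $U$, and zero outside $D'$. On $U$ we have $H'\ge H-g(\mathcal C)\ge H/2$. So $m\le2H'/T$ on $D'$.

Split each excursion from $U$ at its first visit to $\mathcal C$, and reverse the first part. The expected number of excursions visiting $\mathcal C$ is then at most
$$\frac12\sum_{b\in E}w_b\,m(x_b)\,\frac{g(\mathcal C)}T\le\frac{h\,g(\mathcal C)}{T^2}\lesssim\frac{h\min(h,t)}{T^2}.\tag{17}$$

Now also condition on no excursion visiting $\mathcal C$. A metric graph loop that visits a vertex of $\mathcal C$ visits no vertex outside $\mathcal C$. So it does not affect edges with both endpoints in $D'$. The loops and excursions avoiding $\mathcal C$ realize (G2) in $D'\setminus U$. If $\mathcal A$ occurs, they must join $U$ to some $x_b$ with $b\in E$. We bound this probability by Lemma 9 in $D'$.

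Consecutive edges of $\partial D'$ have comparable $\omega'$-measure. The two edges next to $a$ have measure $\gtrsim\lambda\gg h$, by (9) and (11). So we can extend $E$ on each side by measure between $h$ and $Ch$, obtaining an arc $E'$ that avoids $a$. Then
$$\sum_{b\in E'}m(x_b)\lesssim h/T.$$

Fix $b\in E$. By (10), $\omega'(b)\lesssim N^{-\beta}$, whereas $h\gtrsim r\ge N^{-\beta/2}$. On either side of $b$, the partial sums of $\omega'$ grow by a bounded factor at each step. Fix a large constant $M$, and let $x$ be a power of $M$ in $[N^{-0.9\beta},N^{-0.6\beta}]$. On each side of $b$, the edges with partial sum in $(x,Mx]$ lie in $E'$ and have total measure at least $x$. By (F2), these two groups of edges contribute at least $c$ to $Z'(E'_{>b},E'_{<b})$. There are $\gtrsim L$ values of $x$, so $Z'(E'_{>b},E'_{<b})\gtrsim L$.

By Lemma 9, the conditional probability of $\mathcal A$ is $\lesssim h/(TL)$. Combining this with (17), and then using (15) and the bound $h\lesssim1$ on $\mathcal N$, we get
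$$\mathbb P(\mathcal A\cap\mathcal N)\lesssim\mathbb E\min\Big(1,\frac{h\min(h,t)}{T^2}\Big)+\frac{\mathbb E[h;\mathcal N]}{TL}\lesssim\frac rT\Big(\eta\log\frac1\eta+\frac{\log(1/r)}L\Big).$$
Here $\log(1/r)\lesssim\delta L$. Fix $\eta$ and $\delta$ so small that this bound is at most half the lower bound in (16). Then $\mathbb P(\mathcal N^c)\gtrsim r/T=\eta r/t$. ∎

### 4.5 A Riccati inequality

**Proposition 11.** For each $\eta>0$ there is $C(\eta)$ such that, for large $N$ and $\alpha\ge\frac12+C(\eta)/(\log N)^2$, a cluster of loops contained in $R$ joins column $N$ to column $11N$ with probability at least $1-\eta$.

*Proof.* Let $K$ be connected and attached in some setup. Let $t\in\mathcal T$, $\mathcal C=\mathcal C(K)$ and $q(\alpha)=\mathbb P_\alpha(K\text{ reaches }t)$.

Suppose $K$ does not reach $t$, and define $D'$ as in Lemma 8. Since $H'\le H$, a loop $\gamma$ meeting $\mathcal C$ is pivotal whenever $\gamma\cap D'$ reaches $t$ in $D'$. Russo's formula and Lemma 8 give
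$$q'\gtrsim\frac{S_\alpha(t)}t\,\mathbb E_\alpha\big[g(\mathcal C);\ g(\mathcal C)\ge2^{-2\ell},\ K\text{ does not reach }t\big].\tag{18}$$

Now let $K$ be an $r$-seed, and let $x\in\mathcal T$ with $x<t$. With probability at least $F_\alpha(r,x)-q$, the set $K$ reaches $x$ but not $t$, and in that case $g(\mathcal C)\ge x$. The elements of $\mathcal T$ not exceeding $g(\mathcal C)$ have sum at most $2g(\mathcal C)$. Hence
$$q'\ge c\,\frac{S_\alpha(t)}t\Big(\sum_{x\in\mathcal T,\,x<t}xF_\alpha(r,x)-tq\Big).$$

For almost every $\alpha$, the derivative of $F_\alpha(r,t)$ equals $q'$ for a minimizing seed. Multiplying by $t/r$ and summing over $r\in\mathcal R$ gives
$$\partial_\alpha S_\alpha(t)\ge c\,S_\alpha(t)\Big(\sum_{x\in\mathcal T,\,x<t}S_\alpha(x)-S_\alpha(t)\Big).$$
Put $\Sigma_\alpha=\sum_{t\in\mathcal T}S_\alpha(t)$. Summing over $t$ gives
$$\partial_\alpha\Sigma_\alpha\ge\frac c2\,\Sigma_\alpha\Big(\Sigma_\alpha-3\max_tS_\alpha(t)\Big).$$

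By Proposition 10, $\Sigma_{1/2}\gtrsim\ell^2$. As long as $\max_tS_\alpha(t)\le\Sigma_\alpha/6$, we have $\partial_\alpha(1/\Sigma_\alpha)\le-c/4$. Since $\Sigma_\alpha$ is finite, this can last only for an interval of length $\lesssim\ell^{-2}$. So there are $\alpha_1\le\frac12+C\ell^{-2}$ and $t\in\mathcal T$ such that
$$S_\alpha(t)\gtrsim\ell^2\qquad\text{for all }\alpha\ge\alpha_1.$$

For this $t$, take the setup $D=R$, $\lambda=c_1t/\psi_*$. By (8), we can choose the constant $c_1\le1$ so that $H<t$ outside $Q$. Let $K$ be column $11N$ of $R$. By Harnack, $g(K)\gtrsim t$, so $g(K)\ge2^{-2\ell}$ for large $N$. In this setup, reaching $t$ means being connected to $Q$.

By (18), $q'\gtrsim\ell^2(1-q)$ for $\alpha\ge\alpha_1$. Hence $1-q(\alpha)\le\exp(-c\ell^2(\alpha-\alpha_1))$. Since $\ell\asymp\log N$, the proposition follows. ∎

## 5. Proofs of the theorems

The constants depend only on $\Lambda$, so Propositions 7 and 11 apply to all translates and quarter-turn rotations of their rectangles. We use the Liggett–Schonmann–Stacey theorem [15]: a $\{0,1\}$-valued field with fixed range of dependence and marginals close enough to 1 dominates a product measure of any prescribed density below 1.

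**Theorem 1, upper bound.** Let $n$ be large and $N=\lfloor n/12\rfloor$. Place squares of side $2N$ on a half-plane grid of spacing $6N$, at heights above $20N$. Call a grid edge *good* if the $8N\times2N$ rectangle spanned by its two squares is crossed lengthwise, and both squares are crossed transversally. We require each of these three crossings to come from the event of Proposition 11 in a suitable fixed copy of $R$.

At $\alpha=\frac12+C(\eta)/(\log N)^2$, each grid edge is good with probability at least $1-3\eta$. The range of dependence on the grid is bounded. For small $\eta$, good edges therefore percolate almost surely. The crossings of adjacent good edges intersect, and all loops used lie in $\mathsf H$ and have diameter at most $n$.

For bounded $n$, enlarge $C$: the loops of length 2 open the edges independently, each with probability at least $1-e^{-\alpha p_0^2}$.

**Theorem 1, lower bound.** Take $N$ and $\alpha$ as in Proposition 7, and tile $\mathbb Z^2$ by blocks of side $N$. Call a block *bad* if edges of loops of diameter at most $n$ join it to a point at distance $N$ from it. This forces a short crossing of one of four $3N\times N$ rectangles, so it has probability at most $4\eta$. The range of dependence between blocks is bounded.

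For small $\eta$, the Peierls argument shows that there is no infinite path of bad blocks. Hence there is no infinite cluster. The middle inequality of Theorem 1 holds by inclusion, and the bounds on $n(\alpha)$ follow by inversion. ∎

**Theorem 2(a).** Percolation for $\alpha>1/2$ follows from Theorem 1. Let $\alpha=1/2$ and $v\in\mathsf H$. Let $K$ be the vertical segment from $v$ to the bottom row, and let $N$ be large. For a much larger rectangle $D\subset\mathsf H$ resting on the boundary, let $J$ be the arc $\{b:|x_b-v|\ge N\}$.

If $\mathcal C(K)$ reaches distance $2N$ from $v$, then by Lemma 1, $\mathcal E_J$ hits it with probability at least $c$. By (3), Lemma 5 with $\zeta=1$, (1) and (W2), the probability of reaching that distance is
$$\lesssim Z(J,K)\lesssim\sum_{u\in K}\psi_J(u)\le C(v)N^{-\beta}.$$
Let $D\uparrow\mathsf H$ and then $N\to\infty$. The cluster of $v$ is almost surely finite. ∎

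**Theorem 2(b).** For the upper bound, take $N=\lfloor\kappa^{-1/3}\rfloor$. By (W3), killing reduces the mass of the loops in $R$ by at most
$$\kappa\sum_{\gamma\subset R}|\gamma|\mu(\gamma)\lesssim\kappa N^2\log N=o(1).$$
So the block construction above still works at $\alpha=\frac12+C/(\log\kappa)^2$.

For the lower bound, take $n=\lceil\kappa^{-2}\rceil$, with $N$, $\alpha$ and bad blocks as in the lower bound of Theorem 1. Call a block *spoiled* if a loop of diameter greater than $n$ comes within distance $N$ of it. An infinite cluster yields an infinite path of blocks, each of them bad or spoiled.

A loop of length $m>n$ spoils at most $Cm/n$ blocks. The loops of length $m$ through a given vertex have $\mu$-mass at most 1. For fixed $\theta>0$, the exponential Markov inequality shows that $j$ given blocks are all spoiled with probability at most
$$e^{-\theta j}\exp\Big(CjN^2\sum_{m>n}(1+\kappa)^{-m}e^{C\theta m/n}\Big)\le(2e^{-\theta})^j,$$
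once $\kappa$ is small. In any path of bad or spoiled blocks, at least half are bad or at least half are spoiled. The Peierls argument therefore applies for $\eta$ small and $\theta$ large. This gives $\alpha_c^\kappa\ge\frac12+c/(\log\kappa)^2$. ∎
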